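\documentclass[12pt]{amsart}
\usepackage{times,amsmath,amsfonts,amssymb,a4wide}
\usepackage{hyperref}

\newtheorem{theor}{Theorem}
\newtheorem*{theo}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dv}{\operatorname{div}}

\title{Kelvin's problem and the root lattices $\mathbb{D}_4$ and $\mathbb{E}_8$.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the Vorono\"i foams of the root lattices $\mathbb{D}_4$ (the $24$-cell honeycomb) and $\mathbb{E}_8$ are strict local solutions of Kelvin's problem: any other periodic partition into cells of the same volume, close enough to one of them, has larger surface area per cell. The competing cells are arbitrary sets of finite perimeter, so that walls may bend and new walls may appear. The period lattice may be deformed, and the size of the neighbourhood does not depend on the number of cells in a period. The proof combines an explicit calibration at the deep holes with a rigidity estimate, and it yields a quadratic stability inequality.
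\end{abstract}

\maketitle

\section*{Introduction.}
Kelvin's problem asks for a partition of $\R^n$ into cells of equal volume with the least surface area per cell. In the plane the answer is the hexagonal honeycomb, by a theorem of Hales \cite{H}, of which Caroccia and Maggi \cite{CM} gave a quantitative form. In dimension $3$, Kelvin's candidate \cite{K} was beaten by that of Weaire and Phelan \cite{WP}. The problem is open in every dimension $n\geq 3$.

In dimensions $4$ and $8$ there are natural candidates, namely the Vorono\"i tessellations of the root lattices $\mathbb{D}_4$ and $\mathbb{E}_8$ (see \cite{CN} for the variant of the problem in which the cells are lattice translates of each other). Unlike the three-dimensional candidates, they are in equilibrium with flat walls. Their singularities are modelled on two cones. The first is the cone over the codimension two skeleton of a regular simplex, which Lawlor and Morgan \cite{LM} proved to be area minimizing by means of \textit{paired calibrations}. The second is covered by the following result.

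\begin{theo}[Brakke \cite{Br}]
For $n\geq 4$, the cone over the $(n-2)$-skeleton of the $n$-cube has the least area among the hypersurfaces that separate the facets of the cube from one another.
\end{theo}

These theorems concern a single vertex, with the surface held fixed around it. They do not decide whether the foam as a whole is locally optimal. In fact, if one prescribes only the mean volume of the cells, then both foams \textit{can} be improved by arbitrarily small perturbations, which split some vertices and create new walls (see Section \ref{fr}). This difficulty does not arise for planar networks with triple junctions, whose local minimality was established by calibrations in \cite{FHLS} and \cite{PP}. The aim of this paper is to settle the local question in dimensions $4$ and $8$.

Let $L$ be $\mathbb{D}_4$ or $\mathbb{E}_8$, scaled to have minimum $2$. Let $n$ be its dimension, $R$ its set of roots and $V$ its Vorono\"i cell. Two points $\lambda,\mu\in L$ are \textit{adjacent} if $\mu-\lambda\in R$. A \textit{periodic foam} is a partition $(\Omega_\lambda)_{\lambda\in L}$ of $\R^n$, up to null sets, into bounded sets of finite perimeter such that
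\begin{equation}
|\Omega_\lambda|=|V|,\qquad \Omega_{\lambda+\gamma}=\Omega_\lambda+M\gamma\qquad(\lambda\in L,\ \gamma\in\Gamma),
\end{equation}
for some invertible matrix $M$ and some sublattice $\Gamma\subset L$ of finite index $N$. Its mean perimeter is
\begin{equation}
\overline{P}=\frac1N\sum_{\lambda\in L/\Gamma}\Per(\Omega_\lambda).
\end{equation}
We say that the foam is \textit{$\delta$-close} to the Vorono\"i foam $(\lambda+V)_{\lambda\in L}$ if there are vectors $p_\lambda$, with $p_{\lambda+\gamma}=p_\lambda+(M-I)\gamma$ for $\gamma\in\Gamma$, such that
\begin{equation}\label{close}
\Omega_\lambda\subset\lambda+p_\lambda+(1+\delta)V,\qquad |p_\lambda-p_\mu|\leq\delta\ \text{ for adjacent }\lambda,\mu .
\end{equation}
The displacements $p_\lambda$ need not be small. Nothing is assumed about the topology of the cells, or about which of them touch.

\begin{theor}\label{mt}
There exist $\delta>0$ and $c>0$, independent of the period, with the following property. Every periodic foam which is $\delta$-close to the Vorono\"i foam of $\mathbb{D}_4$ or $\mathbb{E}_8$ satisfies
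\[
\overline{P}\geq\Per(V),
\]
with equality only if it is congruent to the Vorono\"i foam. Moreover, after a suitable rotation of the foam,
\begin{equation}\label{stab}
\overline{P}-\Per(V)\geq c\,\Big(\Vert M-I\Vert^2+\frac1N\sum_{\lambda\in L/\Gamma}\min_{x\in\R^n}|\Omega_\lambda\triangle(x+V)|^2\Big).
\end{equation}
\end{theor}

For cells of unit volume, the two perimeters are $2^{11/4}$ and $8\sqrt2$. We know of no earlier proof that a foam in dimension $n\geq3$ is locally optimal in this sense. The theorem is a local one, and we do not solve the global problem.

Section \ref{basics} contains the facts we need on the two lattices, and an identity which gives the inequality when no new wall appears. Theorem \ref{mt} is proved in Section \ref{proof}. We first show that the area saved by new walls is an arbitrarily small multiple of a quadratic distance to the Vorono\"i foam, and then bound this distance using the volume constraints. Two special cases are given in Section \ref{ex}.

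\subsection*{Notation}
We write $|E|$ for the volume of a set, $\sigma$ for the $(n-1)$-dimensional Hausdorff measure and $B_r$ for the open ball of radius $r$ about $0$. The letters $c$ and $C$ stand for positive constants that depend only on $L$ and may change from line to line. Any further dependence is shown by a subscript. For sets of finite perimeter we use the divergence theorem for Lipschitz fields, slicing by lines, the structure of finite partitions and the Poincar\'e inequality in $BV$. All of these can be found in \cite[Chapters 3 and 4]{AFP}.

\section{Basics.}\label{basics}
\subsection{The two lattices.}
The following facts are classical \cite[Chapter 21]{CS}. One has
\[
V=\{x\mid\alpha\cdot x\leq1\text{ for all }\alpha\in R\}\subset\overline{B}_1 .
\]
The facets of $V$ are congruent, and their centres are the points $\alpha/2$. Hence $\Per(V)=\sqrt2\,n|V|$.

For $x\in\R^n$, the set $S(x)$ of lattice points nearest to $x$ is the vertex set of a face of the Delaunay tessellation. There are two possibilities.
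\begin{enumerate}
\item The face is a regular simplex with edge length $\sqrt2$.
\item The point $x=h$ is a \textit{deep hole}, and $S(h)=\{h\pm e_1,\dots,h\pm e_n\}$ for some orthonormal basis $(e_i)$.
\end{enumerate}
Thus the Vorono\"i cells of two distinct non adjacent points are disjoint, unless these points are $h\pm e_i$ for a deep hole $h$, in which case the cells meet only at $h$. All Delaunay $2$-faces are triangles, so every closed path of adjacent points is a sum of boundaries of triangles of mutually adjacent points.

We shall also use that an odd function $U:R\to\R$ satisfying $U(\alpha+\beta)=U(\alpha)+U(\beta)$ whenever $\alpha,\beta,\alpha+\beta\in R$ is the restriction of a linear form. This follows by induction on the height of a positive root.

\subsection{Walls and their excess.}
Let $(\Omega_\lambda)$ be a periodic foam. The cells indexed by representatives of $L/\Gamma$ form a fundamental domain for $M\Gamma$, so $|\det M|=1$. After applying an orthogonal map to the foam, we may and do assume that \textit{$M$ is symmetric and positive definite}.

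The \textit{wall} $\Sigma_{\lambda\mu}$ is the intersection of the reduced boundaries of $\Omega_\lambda$ and $\Omega_\mu$. On this wall, $\nu$ denotes the outer unit normal of $\Omega_\lambda$. We call the wall \textit{old} if $\lambda$ and $\mu$ are adjacent, and \textit{new} otherwise. Summing over unordered pairs modulo $\Gamma$, we set
\[
X=\sum_{\rm old}\int_{\Sigma_{\lambda\mu}}\big(\sqrt2-(\mu-\lambda)\cdot\nu\big)d\sigma,\qquad
Y=\sum_{\rm new}\int_{\Sigma_{\lambda\mu}}(\mu-\lambda)\cdot\nu\,d\sigma,\qquad
A=\sum_{\rm new}\sigma(\Sigma_{\lambda\mu}).
\]

\begin{proposition}\label{ident}
Every periodic foam satisfies
\begin{equation}\label{id}
\frac{N}{\sqrt2}\big(\overline P-\Per(V)\big)=X+\sqrt2A-Y+N|V|\,(\Tr M^{-1}-n).
\end{equation}
In particular $\overline P\geq\Per(V)$ for every periodic foam without new walls.
\end{proposition}
\proof
Apply the divergence theorem to the field $M^{-1}x-\lambda$ on $\Omega_\lambda$, and sum over $L/\Gamma$. The field is unchanged when $(x,\lambda)$ is replaced by $(x+M\gamma,\lambda+\gamma)$. The two contributions of each wall may therefore be grouped, and we get
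\[
N|V|\Tr M^{-1}=\sum\int_{\Sigma_{\lambda\mu}}(\mu-\lambda)\cdot\nu\,d\sigma .
\]
The total area of the walls modulo $\Gamma$ is $N\overline P/2$, which gives (\ref{id}). Finally $X\geq0$, and $\Tr M^{-1}\geq n$ because $\det M=1$. \qed

\medskip
This is a periodic version of the paired calibrations of \cite{LM}. We define the \textit{excess density} $\omega$ on $\Sigma_{\lambda\mu}$ by
\[
\omega=\sqrt2-(\mu-\lambda)\cdot\nu=\frac1{\sqrt2}\Big|\nu-\frac{\mu-\lambda}{\sqrt2}\Big|^2\ \text{ on old walls},\qquad \omega=1\ \text{ on new walls}.
\]
The total excess per period is $\E=X+A$.

\section{Proof of Theorem \ref{mt}.}\label{proof}
Consider a foam which is $\delta$-close to the Vorono\"i foam. Joining lattice points by paths of adjacent points, we obtain from (\ref{close})
\begin{equation}\label{lip}
|p_\lambda-p_\mu|\leq C\delta\,|\lambda-\mu|\qquad(\lambda,\mu\in L),
\end{equation}
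and hence $\Vert M-I\Vert\leq C\delta$. The rotation that makes $M$ symmetric and positive definite is thus within $C\delta$ of the identity, and applying it only replaces $\delta$ by $C\delta$. We assume this done. We shall decrease $\delta$ finitely many times, always independently of the foam.

\subsection{Local comparison with the Vorono\"i foam.}
Let $\mu,\mu'$ be adjacent and $0<\tau\leq\frac12$. Shrink the open facet between $\mu+V$ and $\mu'+V$ by the factor $1-\tau$ about its centre. Let $Z^\tau_{\mu\mu'}$ be the open right cylinder having this set as its middle section. Its height depends only on $\tau$. We choose it so small that these cylinders are disjoint, and that the closure of each one meets only the two Vorono\"i cells concerned.

Define the \textit{offset} $u_{\mu\mu'}$ by requiring that the half-space
\[
H_{\mu\mu'}=\Big\{x\ \Big|\ (\mu'-\mu)\cdot\Big(x-\frac{\mu+\mu'}2\Big)<u_{\mu\mu'}\Big\}
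\]
and the cell $\Omega_\mu$ occupy the same volume in $Z^{1/2}_{\mu\mu'}+\frac12(p_\mu+p_{\mu'})$. Then
\begin{equation}\label{off}
\begin{gathered}
u_{\mu'\mu}=-u_{\mu\mu'},\qquad |u_{\mu\mu'}-(\mu'-\mu)\cdot p_\mu|\leq C\delta,\\
u_{\mu+\gamma,\mu'+\gamma}=u_{\mu\mu'}+(\mu'-\mu)\cdot(M-I)\gamma\qquad(\gamma\in\Gamma).
\end{gathered}
\end{equation}
For $\lambda\in L$ put
\begin{equation}\label{K}
K_\lambda^2=\min_{q\in\R^n}\ \sum\big(u_{\mu\mu'}-(\mu'-\mu)\cdot q\big)^2,
\end{equation}
where the sum runs over the adjacent pairs in $\lambda+B_4$. The roots span $\R^n$, so the minimizer $q_\lambda$ is unique and $|q_\lambda-p_\lambda|\leq C\delta$.

By the \textit{coordinates at $\lambda$} we mean that space is translated by $-\lambda-q_\lambda$ and the labels by $-\lambda$. In these coordinates $\lambda=q_\lambda=0$. The offsets become $u_{\mu\mu'}-(\mu'-\mu)\cdot q_\lambda$, and those in $B_4$ are at most $K_\lambda\leq C\delta$ in absolute value. By (\ref{close}) and (\ref{lip}),
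\begin{equation}\label{near}
\text{each cell $\Omega_\mu$ meeting $B_7$ lies within distance $C\delta$ of $\mu+V$.}
\end{equation}
Still in these coordinates, set
\[
g_\mu(x)=\frac12\Big(|x-\mu|^2-\min_{\mu'\in L}|x-\mu'|^2\Big),\qquad G=g_\mu\ \text{ on }\Omega_\mu .
\]
The function $g_\mu$ is non negative and vanishes exactly on $\mu+V$. We define
\[
\D_\lambda=\int_{B_2}G\,dx,\qquad \E_\lambda=\int_{B_6}\omega\,d\sigma,\qquad \D=\sum_{\lambda\in L/\Gamma}\D_\lambda,
\]
the second integral being taken over all walls. The numbers $K_\lambda$, $\D_\lambda$ and $\E_\lambda$ are $\Gamma$-periodic. The balls involved have bounded overlap, so $\sum_{L/\Gamma}\E_\lambda\leq C\E$.

\subsection{The deep holes.}
The next lemma is an explicit variant of Brakke's calibration of the cone over the cube. We need two strict inequalities from it: the constant $1.41$ is less than $\sqrt2$, and the lower bound for the divergence has a positive coefficient.

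Let $e_1,\dots,e_n$ be an orthonormal basis, and let $e,f$ range over $\{\pm e_i\}$. For $y\neq0$ put
\[
m=\max_e\,e\cdot y,\qquad s_e=1-\frac{e\cdot y}m\in[0,2].
\]
Define a function $\varphi$ on $[0,2]$ by $\varphi(s)=\varphi(2-s)=0.23s-0.045s^2$ for $0\leq s\leq1$, and set
\[
a(s)=2.95\int_0^s\varphi,\qquad b(s)=\frac4n\varphi(s),\qquad W_e(y)=a(s_e)\,e+b(s_e)\frac ym .
\]
The fields $W_e$ are bounded, and locally Lipschitz away from $0$.

\begin{lemma}\label{calib}
Let $n\geq4$ and $v_e=W_e-e$. Then
\begin{enumerate}
\item $|v_e-v_{-e}|=1.41$,
\item $|v_e-v_f|\leq\sqrt2$ if $e\cdot f=0$,
\item $\dv W_e\geq b(s_e)/(20m)$ almost everywhere.
\end{enumerate}
\end{lemma}
\proof
One has $a(1)=0.295$ and $a(s)+a(2-s)=0.59$. Since $s_{-e}=2-s_e$, we get $v_e-v_{-e}=-1.41\,e$, which is (1).

For (2), we may assume by symmetry that $B=b(s_e)-b(s_f)\geq0$. Write $s=s_e$, so that $B\leq b(s)$. The component of $v_e-v_f$ along $e$ is $a(s)-1+B(1-s)$. The component along $f$ is at most $1+B$ in absolute value, and each of the others is at most $B$. Therefore $|v_e-v_f|^2\leq Q(s,B)$, where
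\begin{align*}
Q(s,B)&=\big(1-a(s)-B(1-s)\big)^2+(1+B)^2+(n-2)B^2\\
&=2-2a(s)+2Bs+\big(a(s)+B(1-s)\big)^2+(n-1)B^2 .
\end{align*}
Suppose first that $s\leq1$. We have $B\leq\varphi(s)$ and $(n-1)B^2\leq3\varphi(s)^2$. Moreover
\begin{align*}
2a(s)-2s\varphi(s)&=s^2(0.2185+0.0015s),\\
a(s)+(1-s)\varphi(s)&=s(0.23+0.06425s+0.00075s^2)\leq s(0.23+0.065s),
\end{align*}
and
\[
(0.23+0.065s)^2+3(0.23-0.045s)^2=0.2116-0.0322s+0.0103s^2\leq0.2116 .
\]
Hence $Q(s,B)\leq2$. Suppose next that $s\geq1$. On $[1,2]$ the function $b$ decreases and $a'\geq b$, so that
\[
0\leq1-a(s)+B(s-1)\leq1-a(1).
\]
It follows that $Q(s,B)\leq Q(1,b(1))\leq2$.

For (3), consider the open cone on which $m=f\cdot y$. If $f=\pm e$, then $b(s_e)=0$ and $W_e$ is constant there. Otherwise $e\cdot\nabla s_e=-1/m$. As $b(s_e)/m$ is homogeneous of degree $-1$, we find
\[
\dv W_e=\frac{(n-1)b(s_e)-a'(s_e)}m=(0.2625\,n-1)\frac{b(s_e)}m\geq\frac{b(s_e)}{20m}.
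\]
\qed

\begin{proposition}\label{holes}
For every $\eta>0$ there is $\delta(\eta)>0$ such that, if $\delta\leq\delta(\eta)$,
\[
X+\sqrt2A-Y\geq10^{-3}\,\E-\eta\,\D .
\]
\end{proposition}
\proof
For each deep hole $h$ choose $\lambda\in S(h)$, compatibly with translation by $\Gamma$. We work in the coordinates at $\lambda$ and put $y=x-h$.

Fix a small constant $\rho>0$. The cube $\{m\leq\rho\}$ is contained in $B_2$, and on it $g_{h+e}=m-e\cdot y=ms_e$. For small $\delta$, a neighbourhood of this cube meets only the cells $\Omega_{h+e}$. In the original coordinates, the cubes attached to distinct holes are disjoint by (\ref{lip}). Let $0<r<\rho/2$. If $\delta$ is small enough in terms of $r$, then (\ref{near}) shows that every new wall is of the form $\Sigma_{h+e,h-e}$ and lies in the corresponding cube $\{m<r\}$. It also shows that $g_{h+e}<2r$ on $\Omega_{h+e}$.

Let $\psi$ be a fixed smooth function with values in $[0,1]$, equal to $1$ on $[0,\rho/2]$ and to $0$ on $[\rho,\infty)$. Put
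\[
\chi(m)=\psi(m)\min\big(1,(r/m)^{1/20}\big),\qquad w_e=\chi(m)W_e .
\]
Almost everywhere,
\[
\dv w_e=\chi\,\dv W_e+\chi'\,\big(b(s_e)+a(s_e)\,e\cdot\nabla m\big).
\]
The term $a(s_e)\,e\cdot\nabla m$ vanishes unless $\nabla m=-e$, and in that case $g_{h+e}=2m$. On $\Omega_{h+e}$ this forces $m<r$, where $\chi'=0$. By Lemma \ref{calib}(3), the derivative of $(r/m)^{1/20}$ is compensated by $\dv W_e$, so only the derivative of $\psi$ remains. Since $b(s_e)\leq g_{h+e}/m$, we obtain
\begin{equation}\label{divw}
\dv w_e\geq-Cr^{1/20}g_{h+e}\qquad\text{on }\Omega_{h+e}.
\end{equation}

We now apply the divergence theorem to $w_e$ on $\Omega_{h+e}$. The singularity at $y=0$ is harmless, because cutting off a bounded field in a ball of radius $t$ produces an error $O(t^{n-1})$. Summing over $e$ gives
\[
\sum_{\{e,f\}}\int_{\Sigma_{h+e,h+f}}(w_e-w_f)\cdot\nu\,d\sigma\geq-Cr^{1/20}\D_\lambda .
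\]
If $e\cdot f=0$, the vector $f-e+w_e-w_f$ is a convex combination of $f-e$ and $v_e-v_f$. Its length is at most $\sqrt2$, so the integrand is at most $\omega$. If $f=-e$, then $\chi=1$ on the wall, and the integrand is at most $1.41-(f-e)\cdot\nu$.

We sum over the deep holes modulo $\Gamma$. Each $\lambda$ is used a bounded number of times, so that for $r$ small enough in terms of $\eta$,
\[
X+1.41A-Y\geq-\eta\D .
\]
Thus $X+\sqrt2A-Y\geq0.004A-\eta\D$. On the other hand $Y\leq2A$, which gives $X+\sqrt2A-Y\geq X-A$. The proposition follows by averaging these two bounds with weights $0.998$ and $0.002$. \qed

\subsection{Walls and junctions.}
It remains to bound $\D$ by a fixed multiple of $\E+N\Vert M-I\Vert^2$. In the next three lemmas we use the coordinates at a given $\lambda\in L$. We begin with the interior of a wall.

\begin{lemma}\label{wall}
Let $\mu,\mu'\in B_4$ be adjacent, let $0<\tau\leq\frac14$ and put $Z=Z^\tau_{\mu\mu'}$. If $\delta\leq\delta(\tau)$, then
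\[
|(\Omega_\mu\triangle H_{\mu\mu'})\cap Z|\leq C_\tau\sqrt{\E_\lambda},\qquad \int_ZG\,dx\leq C_\tau(\E_\lambda+K_\lambda^2).
\]
\end{lemma}
\proof
Write the points of $Z$ as $(x',t)$, where $x'$ lies in the middle section $F$ and $t$ is the Euclidean coordinate along $\mu'-\mu$. Write accordingly $\nu=(\nu',\nu_t)$. Put
\[
E=\Omega_\mu\cap Z,\qquad E_v=\{t<v\}\cap Z,\qquad \Sigma=\Sigma_{\mu\mu'}\cap Z,\qquad J=\int_\Sigma(1-\nu_t)\,d\sigma\leq\E_\lambda .
\]
By (\ref{near}), only $\Omega_\mu$ and $\Omega_{\mu'}$ meet $Z$, and $E_{-C\delta}\subset E\subset E_{C\delta}$. The divergence theorem gives, for $|v|\leq C\delta$,
\begin{equation}\label{vert}
\int_\Sigma\nu_t\,d\sigma=\sigma(F),\qquad \int_{E\triangle E_v}|t-v|\,dx=\frac12\int_\Sigma(t-v)^2\nu_t\,d\sigma .
\end{equation}

By continuity we can choose $|v|\leq C\delta$ such that the function
\[
\Phi(x')=\int(\mathbf 1_E-\mathbf 1_{E_v})(x',t)\,|t-v|\,dt
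\]
has mean zero on $F$. Let $T=\int_\Sigma(t-v)^2d\sigma$. The total variation of $\Phi$ is at most $\int_\Sigma|t-v|\,|\nu'|\,d\sigma$, and $|\nu'|^2\leq2(1-\nu_t)$. The Poincar\'e and Cauchy--Schwarz inequalities therefore give $\int_F|\Phi|\leq C_\tau\sqrt{TJ}$.

Almost every vertical line meets $\Sigma$ in an odd number $k(x')$ of points, and
\[
\int_F(k-1)=\int_\Sigma(|\nu_t|-\nu_t)\,d\sigma\leq J .
\]
If $k=1$, the crossing point satisfies $(t-v)^2=2|\Phi(x')|$. If $k\geq3$, then $k\leq\frac32(k-1)$, and each crossing point satisfies $|t-v|\leq C\delta$. Splitting $d\sigma$ into $|\nu_t|\,d\sigma$ and $(1-|\nu_t|)\,d\sigma$, we obtain
\[
T\leq2\int_F|\Phi|+C\delta^2J\leq C_\tau\sqrt{TJ}+CJ .
\]
Hence $T\leq C_\tau J$.

By (\ref{vert}), $|E\triangle E_v|\leq2s\,\sigma(F)+T/s$ for every $s>0$, so $|E\triangle E_v|\leq C_\tau\sqrt J$. Within distance $C\delta$ of the facet, the cylinder used to define $u_{\mu\mu'}$ is contained in $Z$. Comparing volumes in that cylinder gives $|v-u_{\mu\mu'}/\sqrt2|\leq C_\tau\sqrt J$, and the first assertion follows.

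Finally, $G=\sqrt2\,|t|$ on $E\triangle E_0$ and $G=0$ elsewhere in $Z$. By (\ref{vert}) with $0$ in place of $v$,
\[
\int_ZG\,dx\leq C\big(T+v^2\sigma(\Sigma)\big).
\]
Since $\sigma(\Sigma)=\sigma(F)+J$, $|v|\leq1$ and $v^2\leq C_\tau(J+K_\lambda^2)$, this proves the second assertion. \qed

\medskip
Near the faces of higher codimension we use an inequality of Hardy type.

\begin{lemma}\label{junction}
For small $\delta$ one has $\D_\lambda\leq C(\E_\lambda+K_\lambda^2)$.
\end{lemma}
\proof
We claim that every $x_0\in B_3$ has a neighbourhood $U$, independent of the foam, such that
\[
\int_UG\,dx\leq C_{x_0}(\E_\lambda+K_\lambda^2)\qquad\text{for }\delta\leq\delta(x_0).
\]
The lemma then follows from the compactness of $\overline B_2$. We argue by induction on the affine dimension $k$ of $S=S(x_0)$. If $k=0$, then $G$ vanishes near $x_0$ by (\ref{near}). If $k=1$, then $x_0$ lies in one of the cylinders of Lemma \ref{wall}.

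Let $k\geq2$. Let $z$ be the barycentre of $S$, let $\Pi$ be the linear span of $S-z$, and let $y$ be the orthogonal projection of $x-x_0$ on $\Pi$. Near $x_0$ only the cells $\Omega_\mu$ with $\mu\in S$ occur, and $g_\mu=\max_{\mu'\in S}(\mu'-\mu)\cdot y$. For $\mu\in S$ put
\[
\xi_\mu=g_\mu\,y+\tfrac98\,g_\mu^2\,(\mu-z).
\]
All points of $S$ are at the same distance from $z$, so $(\mu-z)\cdot(\mu'-\mu)=-\frac12|\mu'-\mu|^2$. In the interior of $\mu'+V$ we therefore have
\[
\dv\xi_\mu=\big(k+1-\tfrac98|\mu'-\mu|^2\big)g_\mu\geq\tfrac12g_\mu .
\]
Indeed $|\mu'-\mu|^2\leq2$ for a simplex, while $|\mu'-\mu|^2\leq4$ and $k=n\geq4$ at a deep hole.

If $\mu,\mu'\in S$ are adjacent, then $g_\mu-g_{\mu'}=(\mu'-\mu)\cdot y$, and so
\[
(\xi_\mu-\xi_{\mu'})\cdot(\mu'-\mu)=(g_\mu-g_{\mu'})^2-\tfrac98(g_\mu^2+g_{\mu'}^2)\leq-\tfrac18(g_\mu^2+g_{\mu'}^2).
\]
Since $|\xi_\mu|\leq Cg_\mu$, it follows that on $\Sigma_{\mu\mu'}$
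\[
(\xi_\mu-\xi_{\mu'})\cdot\nu\leq-\tfrac1{8\sqrt2}(g_\mu^2+g_{\mu'}^2)+C(g_\mu+g_{\mu'})\sqrt\omega\leq C\omega .
\]
The bound $C\omega$ holds trivially on new walls.

Take a smooth cut-off function $\chi=\chi_1(y)\chi_2(x-x_0-y)$ with values in $[0,1]$ and small support in $B_3$, where $\chi_1$ and $\chi_2$ are equal to $1$ near $0$. The fields $\xi_\mu$ take their values in $\Pi$, so the derivatives of $\chi_2$ do not contribute to $\dv(\chi\xi_\mu)$. Applying the divergence theorem on each $\Omega_\mu$ and summing, we get
\[
\frac12\int\chi G\,dx\leq C\E_\lambda+C_{x_0}\int_{U'}G\,dx,
\]
where $U'$ is the support of $\chi_2\nabla\chi_1$. On the compact set $U'$ one has $y\neq0$, so that $S(x)$ spans a proper face of the convex hull of $S$. By the induction hypothesis, $U'$ is covered by finitely many neighbourhoods on which the claim holds. This proves the claim for $x_0$. \qed

\subsection{The offsets.}
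We now show that the offsets almost have zero circulation and zero divergence. The second statement is the only step that uses the volumes of the individual cells.

\begin{lemma}\label{compat}
Let $\varepsilon>0$ and $\delta\leq\delta(\varepsilon)$.
\begin{enumerate}
\item If $\lambda,\mu,\mu'$ are mutually adjacent, then $|u_{\lambda\mu}+u_{\mu\mu'}+u_{\mu'\lambda}|\leq C\sqrt{\E_\lambda}$.
\item $\big|\sum_{\alpha\in R}u_{\lambda,\lambda+\alpha}\big|\leq\varepsilon K_\lambda+C_\varepsilon\sqrt{\E_\lambda}$.
\end{enumerate}
\end{lemma}
\proof
Neither sum changes when we pass to the coordinates at $\lambda$. In these coordinates the offsets are $O(\delta)$, so we may assume that $\E_\lambda\leq1$.

1. Let $\Lambda$ be the vector field equal to $\kappa$ on $\Omega_\kappa$, for $\kappa\in L$. Its derivative is the measure $(\kappa'-\kappa)\otimes\nu\,d\sigma$ on $\Sigma_{\kappa\kappa'}$. On every wall $\sqrt2\leq(\kappa'-\kappa)\cdot\nu+4\omega$. Testing $\dv\Lambda$ against a fixed cut-off function, we see that the walls have total area at most $C(1+\E_\lambda)\leq C$ in $B_2$. Since $|(\kappa'-\kappa)\wedge\nu|\leq C\sqrt\omega$, the antisymmetric part of the derivative of $\Lambda$ has mass at most $C\sqrt{\E_\lambda}$ in $B_2$.

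Let $\widetilde\Lambda$ be the convolution of $\Lambda$ with a fixed even mollifier of small support. By Stokes' theorem, the circulation of $\widetilde\Lambda$ around the triangle $\lambda\mu\mu'$ is $O(\sqrt{\E_\lambda})$.

Each side $[\kappa,\kappa']$ of this triangle crosses a single facet, at its centre. By Lemma \ref{wall} and (\ref{near}), in computing the integral along this side we may replace $\Omega_\kappa$ and $\Omega_{\kappa'}$ by $H_{\kappa\kappa'}$ and its complement, with an error $O(\sqrt{\E_\lambda})$. The complement contains the fraction $\frac12(1-u_{\kappa\kappa'})$ of the side. Up to the same error, the integral is thus
\[
(\kappa'-\kappa)\cdot\kappa+1-u_{\kappa\kappa'}=\tfrac12\big(|\kappa'|^2-|\kappa|^2\big)-u_{\kappa\kappa'} .
\]
Adding the three sides gives (1).

2. Up to a null set, $\Omega_0\triangle V$ is contained in $B_2\cap\{G>0\}$. If $x\in\Omega_\kappa$ and $0<G(x)\leq s$, then $0<\alpha\cdot(x-\kappa)-1\leq s$ for some root $\alpha$. Hence $B_2\cap\{0<G\leq s\}$ is covered by a bounded number of slabs of width $s$, while $|B_2\cap\{G>s\}|\leq\D_\lambda/s$. Optimizing in $s$, we record for later use that
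\begin{equation}\label{sym}
|\Omega_0\triangle V|\leq C\sqrt{\D_\lambda}.
\end{equation}

Now let $\tau\leq\frac14$ and $\delta\leq\delta(\tau)$. The part of $\Omega_0\triangle V$ outside the cylinders $Z^\tau_{0\alpha}$ lies within distance $C\tau$ of the $(n-2)$-skeleton of $V$. Every hyperplane section of this neighbourhood of the skeleton has area at most $C\tau$. The volume of that part is therefore at most
\[
\inf_{s>0}\,(C\tau s+\D_\lambda/s)\leq C\sqrt{\tau\D_\lambda}\leq C\sqrt\tau\,\big(K_\lambda+\sqrt{\E_\lambda}\big),
\]
by Lemma \ref{junction}, with $C$ independent of $\tau$. Let $\sigma_0$ be the area of a facet of $V$. By Lemma \ref{wall},
\[
|\Omega_0\cap Z^\tau_{0\alpha}|-|V\cap Z^\tau_{0\alpha}|=(1-\tau)^{n-1}\sigma_0\,\frac{u_{0\alpha}}{\sqrt2}+O_\tau(\sqrt{\E_\lambda}).
\]
We sum over $\alpha$, use $|\Omega_0|=|V|$, and choose $\tau$ small in terms of $\varepsilon$. This gives (2). \qed

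\begin{proposition}\label{rigid}
For small $\delta$,
\[
\D+\sum_{\lambda\in L/\Gamma}K_\lambda^2\leq C_1\big(\E+N\Vert M-I\Vert^2\big),
\]
where $C_1$ depends only on $L$.
\end{proposition}
\proof
We return to the original coordinates. For $\alpha\in R$ put
\[
U_\alpha(\lambda)=u_{\lambda,\lambda+\alpha}-\alpha\cdot(M-I)(\lambda+\alpha/2).
\]
By (\ref{off}), $U_\alpha$ is a function on $L/\Gamma$, and $U_{-\alpha}(\lambda+\alpha)=-U_\alpha(\lambda)$. At bounded distance from a given lattice point, the subtracted term has the form $\alpha\cdot q+O(\Vert M-I\Vert)$ with $q$ fixed. Replacing $u$ by $U$ therefore changes $K_\lambda$, and the two sums in Lemma \ref{compat}, by $O(\Vert M-I\Vert)$.

Let $D_\alpha f(\lambda)=f(\lambda+\alpha)-f(\lambda)$ act on $\ell^2(L/\Gamma)$. These operators and their adjoints all commute, which gives the discrete form of the usual div--curl identity:
\begin{equation}\label{gaffney}
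\sum_{\alpha,\beta\in R}\Vert D_\alpha U_\beta\Vert^2=\frac12\sum_{\alpha,\beta\in R}\Vert D_\alpha U_\beta-D_\beta U_\alpha\Vert^2+\Big\Vert\sum_{\alpha\in R}D_\alpha^*U_\alpha\Big\Vert^2 .
\end{equation}
Here $\sum_\alpha D_\alpha^*U_\alpha=-2\sum_\alpha U_\alpha$. Furthermore $D_\alpha U_\beta-D_\beta U_\alpha$ is the circulation of $U$ around a closed path of length $4$. There are finitely many such paths up to translation, so this is a sum of a bounded number of circulations around nearby triangles. By Lemma \ref{compat}, the right-hand side of (\ref{gaffney}) is at most
\begin{equation}\label{rhs}
C\varepsilon^2\sum_{L/\Gamma}K_\lambda^2+C_\varepsilon\E+CN\Vert M-I\Vert^2 .
\end{equation}

Next, suppose that all the differences $D_\alpha U_\beta$, and all the circulations of $U$ around triangles, vanish in a sufficiently large fixed ball about $\lambda$. Then, for $\mu\in\lambda+B_4$, the value $U_\beta(\mu)$ does not depend on $\mu$. It is odd and additive in $\beta$, hence linear, and the expression (\ref{K}) formed with $U$ vanishes. We are dealing with non negative quadratic forms in a bounded number of variables. Consequently, for arbitrary $U$, that expression is at most $C$ times the sum of the squares of these differences and circulations.

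Summing over $L/\Gamma$, and using Lemma \ref{compat}(1) once more, we find that $\sum K_\lambda^2$ is itself bounded by an expression of the form (\ref{rhs}). We fix $\varepsilon$ so that $C\varepsilon^2\leq\frac12$ and absorb the first term. The bound for $\D$ then follows from Lemma \ref{junction}. \qed

\subsection{End of the proof.}
The eigenvalues $t_i$ of $M$ are close to $1$ and have product $1$, so that
\[
\Tr M^{-1}-n=\sum_i\big(t_i^{-1}-1+\log t_i\big)\geq c\Vert M-I\Vert^2 .
\]
Propositions \ref{ident} and \ref{holes} thus give
\[
\frac N{\sqrt2}\big(\overline P-\Per(V)\big)\geq c_1\big(\E+N\Vert M-I\Vert^2\big)-\eta\D,
\]
where $c_1>0$ depends only on $L$. We take $\eta=c_1/(2C_1)$, and then $\delta\leq\delta(\eta)$. By Proposition \ref{rigid},
\[
\frac N{\sqrt2}\big(\overline P-\Per(V)\big)\geq\frac{c_1}2\big(\E+N\Vert M-I\Vert^2\big)\geq\frac{c_1}{2C_1}\Big(\D+\sum_{L/\Gamma}K_\lambda^2\Big).
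\]
Together with (\ref{sym}), this proves (\ref{stab}).

If $\overline P=\Per(V)$, then all $K_\lambda$ and $\D_\lambda$ vanish. The vanishing of the $K_\lambda$ shows that $q_\lambda=q_\mu$ for adjacent $\lambda,\mu$, so all the $q_\lambda$ are equal to one vector $q$. By (\ref{sym}), $\Omega_\lambda=\lambda+q+V$ up to a null set, for every $\lambda$. Theorem \ref{mt} is proved. \qed

\section{Examples.}\label{ex}
We spell out the two extreme cases of the theorem. The first is that of one cell per period, in which the lattice itself varies.

\begin{corollary}
Let $\det M=1$ and $\Vert M-I\Vert\leq\delta/2$. Every fundamental domain $\Omega\subset(1+\delta)V$ of the lattice $ML$ satisfies $\Per(\Omega)\geq\Per(V)$, with equality only if $M$ is a rotation and $\Omega$ is a translate of $MV$. In particular $\mathbb{D}_4$ and $\mathbb{E}_8$ are, up to rotation, strict local minima of the surface area of the Vorono\"i cell among lattices of the same covolume.
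\end{corollary}
\proof
We may assume that $\Omega$ has finite perimeter. Apply Theorem \ref{mt} with $\Gamma=L$, $\Omega_\lambda=\Omega+M\lambda$ and $p_\lambda=(M-I)\lambda$. The last assertion holds because the Vorono\"i cell depends continuously on the lattice. \qed

\medskip
The second case is that of a perturbation of finitely many cells. Their number is unrestricted, because $\delta$ does not depend on the period.

\begin{corollary}
Let $(\Omega_\lambda)_{\lambda\in L}$ be a partition into sets of finite perimeter with $|\Omega_\lambda|=|V|$ and $\Omega_\lambda\subset\lambda+(1+\delta)V$. Assume that $\Omega_\lambda=\lambda+V$ for all $\lambda$ outside a finite set $S$. Then
\[
\sum_{\lambda\in S}\big(\Per(\Omega_\lambda)-\Per(V)\big)\geq0,
\]
with equality only for the Vorono\"i foam.
\end{corollary}
\proof
The cells indexed by $S$ fill $S+V$. Choose $\Gamma$ so that the sets $S+\gamma$, $\gamma\in\Gamma$, are disjoint and do not cover $L$. Repeat the perturbation $\Gamma$-periodically and apply Theorem \ref{mt} with $M=I$. In the case of equality the foam is a translate of the Vorono\"i foam, and the translation is zero because some cell has not moved. \qed

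\section{Final remarks.}\label{fr}
\begin{enumerate}
\item Theorem \ref{mt} fails if only the mean volume of the cells is prescribed. Take a deep hole $h$ and a sparse sublattice $\Gamma$. In the definition of the Vorono\"i cells, replace $|x-\lambda|^2$ by $|x-\lambda|^2-\varepsilon$ for $\lambda\in\{h\pm e_1\}+\Gamma$. For every small $\varepsilon>0$ a new wall appears between the cells of $h+e_1$ and $h-e_1$. Each wall $\Sigma_{\lambda\mu}$ is still orthogonal to $\mu-\lambda$, so $X=0$ and $Y=2A>0$. Identity (\ref{id}), whose proof uses only the total volume, then gives $\overline P<\Per(V)$.

\item The hypothesis $n\geq4$ is used in Lemmas \ref{calib} and \ref{junction}. It cannot be dropped from the first of these, since the cone over the edges of the $3$-cube is not area minimizing \cite{Br}. The lattices $\mathbb{E}_6$ and $\mathbb{E}_7$ have other Delaunay cells and would need further calibrations. We have not treated them.

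\item We have not computed $\delta$, and our notion of closeness is a uniform one: each cell has to stay in a slightly enlarged copy of $V$. Whether the two foams solve Kelvin's problem globally remains open. Proposition \ref{ident} shows that a better periodic foam could not have their adjacency graph, however far it is deformed.
\end{enumerate}

\begin{thebibliography}{11}

\bibitem{AFP} {L. Ambrosio, N. Fusco, D. Pallara}, {\em Functions of bounded variation and free discontinuity problems.} Oxford University Press, 2000.

\bibitem{Br} {K. A. Brakke}, Minimal cones on hypercubes, J. Geom. Anal. {\bf 1} (1991), 329--338.

\bibitem{CM} {M. Caroccia, F. Maggi}, A sharp quantitative version of Hales' isoperimetric honeycomb theorem, J. Math. Pures Appl. {\bf 106} (2016), 935--956.

\bibitem{CN} {A. Cesaroni, M. Novaga}, Minimal periodic foams with equal cells. {\em Anisotropic isoperimetric problems and related topics}, Springer INdAM Series, Springer, 2024.

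\bibitem{CS} {J. H. Conway, N. J. A. Sloane}, {\em Sphere packings, lattices and groups.} Third edition, Springer, New York, 1999.

\bibitem{FHLS} {J. Fischer, S. Hensel, T. Laux, T. M. Simon}, Local minimizers of the interface length functional based on a concept of local paired calibrations, preprint, 2022.

\bibitem{H} {T. C. Hales}, The honeycomb conjecture, Discrete Comput. Geom. {\bf 25} (2001), 1--22.

\bibitem{LM} {G. Lawlor, F. Morgan}, Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms, Pacific J. Math. {\bf 166} (1994), 55--83.

\bibitem{PP} {A. Pluda, M. Pozzetta}, Minimizing properties of networks via global and local calibrations, Bull. Lond. Math. Soc. {\bf 55} (2023), 3029--3052.

\bibitem{K} {W. Thomson (Lord Kelvin)}, On the division of space with minimum partitional area, Phil. Mag. {\bf 24} (1887), 503--514.

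\bibitem{WP} {D. Weaire, R. Phelan}, A counter-example to Kelvin's conjecture on minimal surfaces, Phil. Mag. Lett. {\bf 69} (1994), 107--110.

\end{thebibliography}
\end{document}
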